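\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{introa}{Corollary~\ref{cor:proper}}
\newtheorem*{introb}{Corollary~\ref{cor:normal}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exm}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\OSpec}{\operatorname{OSpec}}
\newcommand{\Rdim}{\operatorname{Rdim}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\D}{\mathbf D}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
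\newcommand{\K}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Orlov spectra of normal projective varieties have no gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{Or} Orlov asked whether the generation times in the bounded derived category of a quasi-projective scheme form an interval of integers. Ballard, Favero and Katzarkov \cite{BFK} proposed to use the gaps in this set as obstructions to rationality. We show that no normal projective variety over an algebraically closed field of characteristic zero has a gap. More precisely, apart from the point and the curves of genus at most one, every integer from the Rouquier dimension onwards is a generation time, and this holds in all characteristics. The main step is a general theorem, proved with iterated mapping cones. It implies that for a differential graded algebra with finite dimensional cohomology the set of generation times is finite or an interval.
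\end{abstract}

\tableofcontents

\section{Introduction: Motivation and summary of the main results}

\subsection{Motivation}
One way to study a triangulated category $\T$ is to fix an object $G$ and to build other objects from it. Finite direct sums, shifts and direct summands are free of charge, and one counts the mapping cones. If a bounded number of cones suffices for all objects of $\T$, then $G$ is a \emph{strong generator}, and the least bound is its \emph{generation time}. For example, a finite dimensional algebra of finite global dimension generates its bounded derived category, and its generation time is the global dimension.

The generation time depends on $G$. To get an invariant of $\T$ one collects the generation times of all strong generators. This set is the \emph{Orlov spectrum} $\OSpec\T$, and its minimum is the \emph{Rouquier dimension} $\Rdim\T$. A \emph{gap} is a maximal run of missing integers between two elements of the spectrum. For a variety $X$ we write $\OSpec X$ and $\Rdim X$ for these invariants of the bounded derived category $\D^b(X)$ of coherent sheaves.

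It is hard to prescribe a generation time exactly. A lower bound needs one object that is difficult to build, while an upper bound concerns all objects at once, and the usual estimates differ by a factor. Moreover, adding a single cone to a generator can halve its generation time, since the new object may be used over and over again. Our aim is to find a way of changing a generator that raises its generation time by at most one.

\subsection{The results of Orlov and of Ballard, Favero and Katzarkov}
Rouquier \cite{Ro} proved that $\dim X\leq\Rdim X\leq 2\dim X$ for a smooth quasi-projective variety $X$. Orlov \cite{Or} showed that smooth quasi-projective curves have Rouquier dimension one. He computed the spectrum $\{1\}$ for smooth affine curves and $\{1,2\}$ for $\PP^1$. He then asked whether the spectrum of a (smooth) quasi-projective scheme is bounded, and whether it is an interval \cite[Questions~12 and~13]{Or}. The second question is the subject of this paper.

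Ballard, Favero and Katzarkov \cite{BFK} work over an algebraically closed field of characteristic zero. They show that an elliptic curve has spectrum $\{1,2,3,4\}$. They also show that gaps do occur in triangulated categories: the singularity category of an $A_{n-1}$ singularity has spectrum
\begin{equation}\label{eq:An}
\{\lceil N/s\rceil-1\mid s\geq 1\},\qquad N=\lfloor n/2\rfloor.
\end{equation}
They bound the gaps along the sequences of generators obtained by mutating a semi-orthogonal decomposition. They conjecture that every gap of a smooth variety has length at most the largest Rouquier dimension of the components of such a decomposition. Together with two further conjectures this would make long gaps birational invariants, and they suggest proving the irrationality of a generic cubic fourfold in this way. See \cite{IKP,KK} for developments of this programme. More recently, Pirozhkov \cite{Pi} has bounded the generation time of certain generators on curves in terms of the genus.

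\subsection{Organisation of the paper and the main results}
Our constructions resemble those of Schmidt's thesis \cite{Sc}. He builds modules over a differential graded algebra by iterated mapping cones. He spaces the steps so that distant cells do not interact, and he controls morphisms one cell at a time. His purpose is to count Auslander--Reiten components; in \cite[Section~6.3]{Sc} he also computes the levels of such modules for spheres, which suggested our topic. We apply iterated cones twice: to functors in Section~3, and to line bundles on a curve in Section~4.

In the second section we collect the known results that we need.

In the third section we apply a tower of cones of functors to a module that is itself an iterated cone. Inside the resulting double filtration we single out a staircase. When its steps are spaced correctly, it cuts a generator into slightly smaller pieces at the cost of one additional cone. A discrete intermediate value argument then gives Theorem~\ref{thm:interval}, which has the following special case.

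\begin{introa}
Let $A$ be a differential graded algebra with finite dimensional cohomology, and let $N\in\OSpec\D^c(A)$. Then $\OSpec\D^c(A)$ contains every integer $\ell\geq\Rdim\D^c(A)$ with $2(\ell+1)^2\leq N$. In particular, if the spectrum is infinite, then it has no gaps.
\end{introa}

In the fourth section we verify the hypotheses of Theorem~\ref{thm:interval} for projective varieties. Singular varieties need the general form of the theorem, since their derived categories are not $\Ext$-finite. The result is the following answer to Orlov's question.

\begin{introb}
Let $X$ be a normal projective variety over an algebraically closed field $k$.
\begin{enumerate}
\item If $X$ is not a point or a curve of genus at most one, then
$$\OSpec X=\{\ell\in\mathbb Z\mid \ell\geq\Rdim X\}.$$
\item If $k$ has characteristic zero, then $\OSpec X$ is an interval in all cases.
\end{enumerate}
\end{introb}

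Thus the conjectured bound on gaps holds for all smooth projective varieties. At the same time, gaps of $\D^b(X)$ cannot distinguish rational from irrational varieties.

The fifth section lists what remains open. In particular, we do not treat schemes that are not projective.

\subsection{Notation and terminology}
Throughout, $k$ is a field and $A$ is a differential graded (dg) $k$-algebra. We write $\D(A)$ for the derived category, $\D^c(A)$ for its compact objects, and $\Sigma$ for the shift. We put $\Hom^*(M,M')=\bigoplus_i\Hom(M,\Sigma^iM')$.

For a class $\G$ of objects, $\gen\G_1$ consists of the direct summands of finite direct sums of shifts of objects of $\G$. Inductively, $\gen\G_m$ consists of the direct summands of objects $Y$ that lie in a triangle $Y'\to Y\to Y''\to\Sigma Y'$ with $Y'\in\gen\G_{m-1}$ and $Y''\in\gen\G_1$. We say that $\G$ \emph{generates} $\T$ if $\T=\bigcup_m\gen\G_m$. The generation time of $G$ is the least $\ell\geq0$ with $\gen G_{\ell+1}=\T$. If $Z\in\gen\G_j$, then $\gen Z_m\subseteq\gen\G_{jm}$.

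\section{Preliminaries}

Let $Z$ be a homotopically projective dg $A$-module. A \emph{$Z$-cell module of length $m$} is a dg module $Y$ with dg submodules $0=Y^0\subseteq\dots\subseteq Y^m=Y$ such that the inclusions split as maps of graded modules and each $Y_a:=Y^a/Y^{a-1}$ is a finite direct sum of shifts of $Z$.

\begin{lem}\label{lem:cells}
Every object of $\gen Z_m$ is a direct summand in $\D(A)$ of a $Z$-cell module of length $m$.
\end{lem}
\begin{proof}
By \cite[Lemma~2.2.1]{BV} it suffices to pass to direct summands once, at the end of the construction. So the object is a summand of an $m$-fold extension of finite sums $Y_a$ of shifts of $Z$. As $Y_a$ is homotopically projective, the attaching morphism $\Sigma^{-1}Y_a\to Y^{a-1}$ is represented by a chain map. We take $Y^a$ to be its mapping cone.
\end{proof}

We use the ghost lemma in the following form (cf.\ \cite{Ke} and \cite[Lemma~4.11]{Ro}).

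\begin{lem}\label{lem:ghost}
Let $F_0\to F_1\to\dots\to F_l$ be natural transformations between exact functors, or between homological functors. If each of them vanishes on $\gen\G_1$, then their composition vanishes on $\gen\G_l$.
\end{lem}
\begin{proof}
Take a triangle $Y'\to Y\to Y''\to\Sigma Y'$ with $Y'\in\gen\G_{l-1}$ and $Y''\in\gen\G_1$. The composition $F_0Y\to F_1Y\to F_1Y''$ is zero. So $F_0Y\to F_1Y$ factors through $F_1Y'$, or through its image in the homological case. By induction $F_1Y'\to F_lY'$ is zero. Hence $F_0Y\to F_lY$ is zero, and this property passes to direct summands.
\end{proof}

The next proposition lists the geometric results that we quote.

\begin{prop}\label{prop:facts}
Let $X$ be a projective variety over an algebraically closed field, and let $U\subseteq X$ be open.
\begin{enumerate}
\item The category $\D^b(X)$ has a strong generator \cite[Section~7]{Ro}.
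\item The powers of a very ample line bundle generate the perfect complexes on $U$ \cite[Theorem~4]{Or}.
\item Restriction identifies $\D^b(U)$ with the Verdier quotient of $\D^b(X)$ by the complexes supported on $X\setminus U$ (cf.\ \cite{Mi}).
\item If $M$ is a perfect complex on $U$, then $M\oplus\Sigma M$ is the restriction of a perfect complex on $X$ \cite[5.2.2]{TT}.
\item There are a dg algebra $A$ and exact equivalences $\D(\operatorname{Qcoh}X)\simeq\D(A)$ and $\D(\operatorname{Qcoh}(X\times X))\simeq\D(A^{\rm op}\otimes A)$. Under them the Fourier--Mukai functor of a kernel is isomorphic to the derived tensor product with the corresponding bimodule \cite{LS}.
\end{enumerate}
\end{prop}

\section{Intervals in the spectrum}

Let $\mathcal C$ be the dg category of homotopically projective dg $A$-modules. Its homotopy category is $\D(A)$. In this section a \emph{functor} is a dg functor $\mathcal C\to\mathcal C$, and a \emph{morphism of functors} is a closed natural transformation of degree zero. Shifts and mapping cones of functors are formed objectwise.

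\subsection{Towers of mapping cones}
A \emph{tower} is a sequence of functors $\Theta_0\subseteq\Theta_1\subseteq\cdots$ in which $\Theta_{b+1}$ is the mapping cone of a morphism $E_b\to\Theta_b$. Thus $\Theta_{b+1}/\Theta_b=\Sigma E_b$. We put $\Theta_{-1}=0$.

Let $Y$ be a $Z$-cell module of length $m$, and choose a splitting $Y=\bigoplus_aY_a$ of graded modules. A dg functor respects such a splitting. Hence the graded module $\bigcup_b\Theta_b(Y)$ is the direct sum of the pieces
$$Y(a,i):=(\Theta_i/\Theta_{i-1})(Y_a),\qquad 1\leq a\leq m,\quad i\geq0.$$
The sum of the $Y(a',i')$ with $a'\leq a$ and $i'\leq i$ is the dg submodule $\Theta_i(Y^a)$. Therefore the differential satisfies
\begin{equation}\label{eq:d}
d\,Y(a,i)\subseteq\bigoplus_{a'\leq a,\ i'\leq i}Y(a',i').
\end{equation}
For a sequence $\mathbf b=(b_1\geq\dots\geq b_m\geq0)$ we define the \emph{staircase}
$$\Theta_{\mathbf b}(Y):=\bigoplus_{a=1}^m\ \bigoplus_{i\leq b_a}Y(a,i).$$
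By \eqref{eq:d} it is a dg module, and it contains $\Theta_0(Y)$. We prove two properties of staircases.

\begin{lem}\label{lem:null}
Let $L\geq1$, and assume that $\Theta_b(Z)\to\Theta_{b+L}(Z)$ is zero in $\D(A)$ for all $b\geq0$. If $b_a\geq(m+1-a)L$ for all $a$, then the inclusion $\Theta_0(Y)\to\Theta_{\mathbf b}(Y)$ is zero in $\D(A)$.
\end{lem}
\begin{proof}
The inclusion factors through the staircase with $b_a=(m+1-a)L$, so we may assume equality. Put $b_{m+1}=0$. We use induction on $m$, the case $m=0$ being trivial.

Let $\mathbf b'$ be obtained from $\mathbf b$ by replacing $b_1$ with $b_2$, and let $\mathbf b''=(b_2,\dots,b_m)$. There is an exact sequence of dg modules
$$0\to\Theta_{b_2}(Y^1)\to\Theta_{\mathbf b'}(Y)\to\Theta_{\mathbf b''}(Y/Y^1)\to0.$$
The map from $\Theta_0(Y)$ to the last term factors through $\Theta_0(Y/Y^1)\to\Theta_{\mathbf b''}(Y/Y^1)$, which is zero by induction. Hence $\Theta_0(Y)\to\Theta_{\mathbf b'}(Y)$ factors in $\D(A)$ through $\Theta_{b_2}(Y^1)$.

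The inclusion $\Theta_{b_2}(Y^1)\to\Theta_{\mathbf b}(Y)$ factors through $\Theta_{b_2}(Y^1)\to\Theta_{b_1}(Y^1)$. This map is zero, since $b_1=b_2+L$ and $Y^1$ is a finite sum of shifts of $Z$.
\end{proof}

\begin{lem}\label{lem:cut}
Let $j\geq1$ and $b_a=(m+2-a)j$. Then $\Theta_{\mathbf b}(Y)/\Theta_0(Y)$ lies in $\gen{Z'}_{m+1}$, where
$$Z':=\bigoplus_{l=0}^m(\Theta_{(l+1)j}/\Theta_{lj})(Z).$$
\end{lem}
\begin{proof}
For $0\leq c\leq m+1$ let $S^c$ be the sum of the pieces $Y(a,i)$ with $1\leq i\leq(c+1-a)j$. By \eqref{eq:d} these are dg submodules
$$0=S^0\subseteq S^1\subseteq\dots\subseteq S^{m+1}=\Theta_{\mathbf b}(Y)/\Theta_0(Y).$$
Let $Y(a,i)$ be a piece of $S^c$, and let $a'<a$ and $1\leq i'\leq i$. Then $i'\leq(c+1-a)j\leq(c-a')j$, so $Y(a',i')$ lies in $S^{c-1}$. Hence in $S^c/S^{c-1}$ the differential has no components between different values of $a$. We obtain an isomorphism of dg modules
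$$S^c/S^{c-1}\cong\bigoplus_{a=1}^{\min(c,m)}(\Theta_{(c+1-a)j}/\Theta_{(c-a)j})(Y_a).$$
The right hand side lies in $\gen{Z'}_1$.
\end{proof}

Note that $Z'$ does not depend on $Y$. This is the reason for working with a tower of functors.

\subsection{Cutting a generator}
We measure the size of a generator against a fixed class of objects.

\begin{defn}\label{def:measure}
Let $\T\subseteq\D(A)$ be a thick subcategory. A class $\G\subseteq\T$ is a \emph{measuring class} if there is a morphism of functors $u\colon I\to K$ such that the following hold, where $F:=\Sigma^{-1}\cone(u)$.
\begin{enumerate}
\item[(M1)] We have $\G=\gen\G_1$, and $\G$ generates $\T$.
\item[(M2)] Every $M\in\T$ is a direct summand of $I(M)$, and $F(M)\in\G$.
\item[(M3)] For $G\in\G$ we have $K(G)\in\G$, and $\Hom^*(K(G),K(G))$ is finite dimensional.
\end{enumerate}
\end{defn}

The basic example is $\G=\gen G_1$ for a generator $G$ of an $\Ext$-finite category $\T$. Here one takes $I=K=\operatorname{Id}$ and $u=\id$.

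\begin{prop}\label{prop:step}
Let $\G$ be a measuring class in $\T$. Assume that $\T=\gen Z_m$ with $Z\in\gen\G_{j+1}$ and $j\geq2m$. Then $\T=\gen{Z'}_{m+1}$ for some $Z'\in\gen\G_j$.
\end{prop}
\begin{proof}
Choose $G\in\G$ with $Z\in\gen G_{j+1}$, and put $G_1:=K(G)$. We build a tower with steps of two kinds. Let $\Theta_0:=I$, and let $E_0\to\Theta_0$ be the canonical morphism $F\to I$. Then $\Theta_1(M)\cong K(M)$ in $\D(A)$ for all $M$. For $b\geq1$ let $E_b\to\Theta_b$ be the evaluation morphism
$$E_b(M):=\mathcal Hom_A(G_1,\Theta_bM)\otimes_kG_1\longrightarrow\Theta_bM.$$
These later steps form the usual Adams tower of $G_1$ (cf.\ \cite{Ch}).

We claim that for $b\geq1$ the object $\Theta_b(G)$ lies in $\gen{G_1}_1$ and the map $\Theta_b(G)\to\Theta_{b+1}(G)$ is zero. We have $\Theta_1(G)\cong G_1$. Suppose that $\Theta_b(G)\in\gen{G_1}_1$. Then $E_b(G)\in\gen{G_1}_1$ by (M3), and the evaluation $E_b(G)\to\Theta_b(G)$ is a split epimorphism. So the map to its cone $\Theta_{b+1}(G)$ is zero, and this cone is a summand of $\Sigma E_b(G)$. The claim follows by induction.

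By the claim and Lemma~\ref{lem:ghost}, the map $\Theta_b(Z)\to\Theta_{b+j+1}(Z)$ is zero for $b\geq1$. Hence the hypothesis of Lemma~\ref{lem:null} holds with $L=j+2$.

The claim also shows that $\Theta_b(Z)\in\gen{G_1}_{j+1}$ for $b\geq1$. So $\Hom^*(G_1,\Theta_bZ)$ is finite dimensional, and $E_b(Z)\in\gen{G_1}_1\subseteq\G$. We have $E_0(Z)\in\G$ by (M2). Each summand of the object $Z'$ of Lemma~\ref{lem:cut} is filtered by $j$ of the objects $\Sigma E_b(Z)$. Therefore $Z'\in\gen\G_j$.

Now let $M\in\T$. By Lemma~\ref{lem:cells} it is a summand of a $Z$-cell module $Y$ of length $m$, and hence of $\Theta_0(Y)$ by (M2). Put $b_a=(m+2-a)j$. Since $j\geq2m$, we have
$$b_a\geq(m+1-a)(j+2)\qquad\text{for }1\leq a\leq m.$$
By Lemma~\ref{lem:null} the map $\Theta_0(Y)\to\Theta_{\mathbf b}(Y)$ is zero. So $\Theta_0(Y)$ is a summand of $\Sigma^{-1}(\Theta_{\mathbf b}(Y)/\Theta_0(Y))$. Lemma~\ref{lem:cut} gives $M\in\gen{Z'}_{m+1}$.
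\end{proof}

\subsection{The interval theorem}

\begin{thm}\label{thm:interval}
Let $\T\subseteq\D(A)$ be a thick subcategory with a strong generator. Let $\G$ be a measuring class with $\gen\G_N\neq\T$. Then $\OSpec\T$ contains every integer $\ell\geq\Rdim\T$ with $2(\ell+1)^2\leq N$.
\end{thm}
\begin{proof}
For $j\geq1$ define
$$\sigma(j):=\inf\{m\geq1\mid\T=\gen Z_m\text{ for some }Z\in\gen\G_j\}\in\mathbb N\cup\{\infty\}.$$
If $\sigma(j)$ is finite, then an object attaining the infimum has generation time $\sigma(j)-1$. By (M1) we have $\sigma(j)=\Rdim\T+1$ for large $j$. Since $\gen\G_N\neq\T$, we have $j\sigma(j)>N$ for all $j$.

Put $m:=\ell+1$. Then $\sigma(2m)>N/(2m)\geq m$, while $\sigma(j)\leq m$ for large $j$. Let $j$ be the largest integer with $\sigma(j)>m$. Then $j\geq2m\geq2\sigma(j+1)$, so Proposition~\ref{prop:step} applies and gives
$$m<\sigma(j)\leq\sigma(j+1)+1\leq m+1.$$
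Hence $\sigma(j+1)=m$, and $\ell$ is a generation time.
\end{proof}

\begin{cor}\label{cor:proper}
Let $A$ be a differential graded algebra with finite dimensional cohomology, and let $N\in\OSpec\D^c(A)$. Then $\OSpec\D^c(A)$ contains every integer $\ell\geq\Rdim\D^c(A)$ with $2(\ell+1)^2\leq N$. In particular, if the spectrum is infinite, then it has no gaps.
\end{cor}
\begin{proof}
The category $\D^c(A)$ is $\Ext$-finite. Apply the theorem to $\G=\gen G_1$, where $G$ has generation time $N$.
\end{proof}

\begin{rem}
The proofs apply without change to $\mathbb Z/2$-graded dg algebras, and so to the categories with spectrum \eqref{eq:An}. That set has maximum $N-1$ and at most $2\sqrt N+1$ elements. So in the periodic setting the order of magnitude $\sqrt N$ in the corollary cannot be improved.
\end{rem}

\section{The spectrum of a projective variety}

In this section $k$ is algebraically closed, of any characteristic. We write $X^\circ$ for the smooth locus of a variety $X$.

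\begin{thm}\label{thm:main}
Let $X$ be a projective variety such that $X^\circ$ contains a smooth connected projective curve $C$ of genus $g\geq2$. Then $\OSpec X=\{\ell\in\mathbb Z\mid\ell\geq\Rdim X\}$.
\end{thm}

Put $\T:=\D^b(X)$. By Theorem~\ref{thm:interval} it suffices to find, for each $N$, a measuring class $\G$ with $\gen\G_N\neq\T$. We will construct a vector bundle on $C$ with a nilpotent endomorphism $t$ of high order. The class $\G$ will consist of the complexes on whose twisted cohomology $t$ acts as zero. The main difficulty is to show that this class generates $\T$.

\subsection{Preparations for the proof}

\subsubsection{A quotient category}
Embed $X$ in a projective space, and choose linear forms $s_0,s_1$ without a common zero on $C$. They define a finite morphism $\pi\colon C\to\PP^1$, whose degree we call $e$.

Let $\U$ be the category of coherent sheaves $W$ on $C$ such that $\pi_*W$ is a trivial vector bundle. Equivalently, $\Ho^*(C,W(-1))=0$. These are the Ulrich sheaves on $C$ \cite{ES}. The category $\U$ is closed under extensions. It is also closed under kernels and cokernels, since $\pi_*$ is exact and maps between trivial bundles on $\PP^1$ are constant. For $W\in\U$ we have $\Ho^1(C,W)=0$ and
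\begin{equation}\label{eq:free}
\bigoplus_{i\geq0}\Ho^0(C,W(i))=k[s_0,s_1]\otimes_k\Ho^0(C,W).
\end{equation}

Since $C\subseteq X^\circ$, the derived restriction $M|_C$ of an object $M\in\T$ is bounded. For $W\in\U$ we define
$$\Phi_W(M):=\bigoplus_i\Ho^i(C,M|_C\otimes W).$$
Let $\N\subseteq\T$ be the thick subcategory of all $M$ with $\Phi_W(M)=0$ for all $W\in\U$. The $\Phi_W$ induce homological functors on $\T/\N$, naturally in $W$. In particular, the algebra
$$R:=\End_{\T/\N}(\cO_X)$$
acts on $\Phi_W(\cO_X)=\Ho^0(C,W)$, naturally in $W$.

The second part of the following lemma adapts Van den Bergh's description of such bundles as modules over a generalised Clifford algebra \cite{VdB}.

\begin{lem}\label{lem:quot}
\begin{enumerate}
\item The object $\cO_X$ generates $\T/\N$.
\item For $W\in\U$, every $R$-submodule of $\Ho^0(C,W)$ is of the form $\Ho^0(C,W')$ for a subsheaf $W'\subseteq W$ in $\U$.
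\end{enumerate}
\end{lem}
\begin{proof}
(1) The category $\N$ contains $\cO_X(-1)$ and all complexes supported on $X\setminus X^\circ$. It also contains the Koszul complexes
$$\cO_X(i-1)\to\cO_X(i)^2\to\cO_X(i+1)$$
on $s_0,s_1$, since they are exact along $C$. By induction in both directions, every $\cO_X(i)$ lies in the thick subcategory of $\T/\N$ generated by $\cO_X$. Now use Proposition~\ref{prop:facts}(2) and (3) with $U=X^\circ$.

(2) The Koszul complex with $i=0$ shows that $(s_0,s_1)\colon\cO_X^2\to\cO_X(1)$ is invertible in $\T/\N$. So for each linear form $z$ there are $a_z,b_z\in R$ with $z=s_0a_z+s_1b_z$ as morphisms $\cO_X\to\cO_X(1)$.

Let $H'\subseteq\Ho^0(C,W)$ be an $R$-submodule. Then the subspace $k[s_0,s_1]\otimes H'$ of \eqref{eq:free} is stable under multiplication by all linear forms. It is therefore a graded submodule, and it defines a subsheaf $W'\subseteq W$ with $\pi_*W'=H'\otimes\cO_{\PP^1}$. Hence $W'\in\U$ and $\Ho^0(C,W')=H'$.
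\end{proof}

\subsubsection{The basic construction}
A line bundle $L$ lies in $\U$ if and only if $L(-1)$ has degree $g-1$ and no nonzero section. There are infinitely many such $L$, and each has $\dim\Ho^0(C,L)=e$. If $L\not\cong L'$ are two of them, then $\Hom(L,L')=0$ and $\dim\Ext^1(L,L')=g-1\geq1$. This is the only place where we need $g\geq2$.

Let $Q$ be a finite quiver without loops and with at most one arrow from any vertex to any other. Choose pairwise non-isomorphic line bundles $L_w\in\U$, one for each vertex $w$. Cover $C$ by affine open sets $C_0$ and $C_1$. For each arrow $\alpha\colon w\to w'$ choose a morphism $\xi_\alpha\colon L_w\to L_{w'}$ over $C_0\cap C_1$ whose \v Cech class $[\xi_\alpha]\in\Ext^1(L_w,L_{w'})$ is nonzero.

For a finite dimensional nilpotent representation $V$ of $Q$ put
$$\E(V):=\bigoplus_wL_w\otimes V_w,\qquad\xi:=\sum_\alpha\xi_\alpha\otimes V_\alpha.$$
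Let $W(V)$ be obtained by gluing $\E(V)|_{C_0}$ to $\E(V)|_{C_1}$ along the automorphism $1+\xi$. This defines an exact functor $V\mapsto W(V)$, which sends the simple representation at $w$ to $L_w$. So $W(V)$ is an iterated mapping cone with cells $L_w$, and it lies in $\U$.

The relation between such bundles and quivers is known; see Elagin and Lunts \cite{EL}. We prove the statement we need directly.

\begin{lem}\label{lem:sub}
Every subsheaf $W'\subseteq W(V)$ that lies in $\U$ is of the form $W(V')$ for a subrepresentation $V'\subseteq V$.
\end{lem}
\begin{proof}
We first show that a nonzero morphism $f\colon L_w\to W(V)$ has the form $\id\otimes v$, where $v\in V_w$ is killed by all arrows. Let $V^i\subseteq V$ be the subrepresentation killed by all paths of length $i$, so that $V^0=0$. Let $i\geq1$ be minimal such that $f$ factors through $W(V^i)$.

The arrows act as zero on $V^i/V^{i-1}$, so $W(V^i/V^{i-1})=\E(V^i/V^{i-1})$. Hence $f$ is congruent to $\id\otimes v$ modulo $W(V^{i-1})$ for some $v\in V^i_w\setminus V^{i-1}$. If $i=1$ we are done.

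Suppose that $i\geq2$. On $C_\nu$ write $f=\id\otimes v+h_\nu$, where $h_\nu$ has values in $\E(V^{i-1})$. The gluing condition gives
$$h_1-h_0\equiv\sum_\alpha\xi_\alpha\otimes\alpha v\pmod{\E(V^{i-2})}.$$
Thus $\sum_\alpha[\xi_\alpha]\otimes\alpha v$ vanishes in $\bigoplus_{w'}\Ext^1(L_w,L_{w'})\otimes(V^{i-1}/V^{i-2})_{w'}$. Distinct arrows starting at $w$ contribute to distinct summands. So $\alpha v\in V^{i-2}$ for all $\alpha$, and therefore $v\in V^{i-1}$. This is a contradiction.

Now let $W'\neq0$. A composition series of $V$ gives a filtration of $W(V)$ whose quotients are among the $L_w$. Consider the first nonzero intersection of $W'$ with a term of this filtration. It lies in $\U$ and embeds in some $L_w$. The cokernel of this embedding is a torsion sheaf in $\U$, hence zero. So $W'$ contains a copy of $L_w$. By the first part, this copy is $W(kv)$ for a one dimensional subrepresentation $kv$. Apply induction on $\dim V$ to $W'/W(kv)\subseteq W(V/kv)$.
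\end{proof}

Let $\Lambda$ be the quotient of the path algebra of $Q$ by all paths of some fixed length, at least two. We regard finite dimensional left $\Lambda$-modules as nilpotent representations of $Q$.

\begin{prop}\label{prop:dense}
There is an isomorphism $\Ho^0(C,W(V))\cong V^e$, natural in the $\Lambda$-module $V$, with the following property. For every $\lambda\in\Lambda$ there is an element of $R$ that acts on $V^e$ as $\lambda$ acts in each coordinate.
\end{prop}
\begin{proof}
The functor $V\mapsto\Ho^0(C,W(V))$ is exact. So it is isomorphic to $H\otimes_\Lambda-$, where $H:=\Ho^0(C,W(\Lambda))$ is a projective right $\Lambda$-module. Each simple module is sent to a space of dimension $e$. Since $\Lambda$ is basic, it follows that $H\cong\Lambda^e$.

The action of $R$ is natural in $V$. It is therefore given by an algebra homomorphism
$$R\to\End_\Lambda(H)=M_e(\Lambda).$$
It suffices to show that its image $\bar R$ is all of $M_e(\Lambda)$.

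As a left module over itself, $M_e(\Lambda)$ is $H\otimes_\Lambda V$ for the free module $V$ of rank $e$. The subspace $\bar R$ is an $R$-submodule of it. By Lemmas~\ref{lem:quot}(2) and~\ref{lem:sub} we have $\bar R=H\otimes_\Lambda V'$ for a submodule $V'\subseteq V$. So $\bar R$ is a left ideal of $M_e(\Lambda)$, and it contains $1$.
\end{proof}

\subsubsection{A representation with a long Jordan block}
We now choose $Q$ and $V$. The construction is a finite version of the Eilenberg swindle: $V^2$ will be isomorphic to $V$ up to errors that are killed by $t$.

Fix $n\geq2$. The vertices of $Q$ are the words $w$ in the letters $1,2$ that have length $|w|<n$ and are empty or begin with $1$. The \emph{height} of $w$ is $n-|w|$. Whenever $w$ and $w\varepsilon$ are vertices, with $\varepsilon\in\{1,2\}$, there are arrows $w\to w\varepsilon$ and $w\varepsilon\to w$. Put
$$V_w:=k[t]/(t^{n-|w|}).$$
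Let $w\to w\varepsilon$ act as the projection, and let $w\varepsilon\to w$ act as multiplication by $t$.

If we give $t^i\in V_w$ the degree $2i+|w|$, then every arrow raises degrees by one, and all degrees lie between $0$ and $2n-2$. So $V$ is a module over the algebra $\Lambda$ obtained by killing the paths of length $2n$. Multiplication by $t$ is an endomorphism of $V$ with $t^{n-1}\neq0$.

\begin{lem}\label{lem:matrices}
There are matrices $x_1,\dots,x_n\in M_2(\Lambda)$ such that the kernels and cokernels of the maps $x_j\colon V^2\to V^2$, and of the map
$$q:=\operatorname{pr}_2\circ\,x_n\circ\dots\circ x_1\colon V^2\to V,$$
are all killed by $t$.
\end{lem}
\begin{proof}
Write $V^2=\bigoplus V_{w,\varepsilon}$, where $V_{w,\varepsilon}$ is the copy of $V_w$ in the $\varepsilon$-th summand. The height of the pair $(w,\varepsilon)$ is that of $w$. For $2\leq j\leq n$, the assignment
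$$(w,\varepsilon)\mapsto(w\varepsilon,2)$$
is a bijection from the pairs of height $j$ other than $(\emptyset,2)$ to the pairs of height $j-1$ with second entry $2$.

Let $x_1$ be zero on the summands of height $1$ and the identity on all others. For $j\geq2$ let $x_j$ exchange the summands matched by the above bijection. That is, it maps $V_{w,\varepsilon}\to V_{w\varepsilon,2}$ by the projection and $V_{w\varepsilon,2}\to V_{w,\varepsilon}$ by multiplication by $t$. On all remaining summands $x_j$ is the identity. The entries of these matrices are sums of arrows and trivial paths. Their kernels and cokernels on $V^2$ are killed by $t$.

We compute $x_n\cdots x_1$ on each summand.
\begin{itemize}
\item The summands of height $1$ are killed by $x_1$.
\item The summand $V_{\emptyset,2}$ is fixed by all $x_j$.
\item Any other summand $V_{w,\varepsilon}$ has height $j\geq2$. It is fixed by $x_1,\dots,x_{j-1}$, and $x_j$ projects it onto $V_{w\varepsilon,2}$. The latter has height $j-1$, so it is fixed by $x_{j+1},\dots,x_n$.
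\end{itemize}
Thus $q$ is the direct sum of the identity of $V_\emptyset$, one projection $V_w\to V_{w\varepsilon}$ for each nonempty vertex $w\varepsilon$, and the zero map on the summands of height $1$. So $q$ is surjective, and $t$ kills its kernel.
\end{proof}

Put $W:=W(V)$ and $\Phi:=\Phi_W$. The endomorphism $W(t)$ acts on the functor $\Phi$, and we denote this action by $t$ again. We define
$$\G:=\{M\in\T\mid t\,\Phi(M)=0\}.$$

\begin{prop}\label{prop:generates}
The class $\G$ satisfies {\rm(M1)}, and $\cO_X\notin\gen\G_{n-1}$.
\end{prop}
\begin{proof}
It is clear that $\G=\gen\G_1$ and $\N\subseteq\G$. By Lemma~\ref{lem:ghost}, $t^{n-1}$ kills $\Phi(M)$ for all $M\in\gen\G_{n-1}$. It does not kill $\Phi(\cO_X)\cong V^e$. This proves the second assertion.

By Proposition~\ref{prop:dense} there are endomorphisms $\tilde x_j$ of $\cO_X^2$ in $\T/\N$ such that $\Phi(\tilde x_j)$ is the direct sum of $e$ copies of $x_j$. Put $\tilde q:=\operatorname{pr}_2\circ\,\tilde x_n\circ\dots\circ\tilde x_1$. The cones of $\tilde x_1,\dots,\tilde x_n$ and $\tilde q$ are objects of $\T/\N$, hence of $\T$.

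The space $\Phi(\cO_X)$ is concentrated in degree zero. So $\Phi$ sends each of these cones to the kernel of the induced map in degree $-1$ and its cokernel in degree $0$. By Lemma~\ref{lem:matrices} all these cones lie in $\G$.

Let $\mathcal S\subseteq\T/\N$ be the thick subcategory they generate. Modulo $\mathcal S$ the morphisms $\tilde x_j$ and $\tilde q$ are invertible, hence so is $\operatorname{pr}_2\colon\cO_X^2\to\cO_X$. Its cone is $\Sigma\cO_X$, so $\cO_X\in\mathcal S$. By Lemma~\ref{lem:quot}(1) we have $\mathcal S=\T/\N$. Therefore $\N$ and the cones together generate $\T$.
\end{proof}

\subsubsection{The singular locus}
If $X$ is smooth, then (M2) and (M3) hold with $I=K=\operatorname{Id}$. In general we replace the diagonal by a perfect complex that agrees with it away from the singularities. Put $\mathcal I:=\cO_\Delta\oplus\Sigma\cO_\Delta$ on $X\times X$.

\begin{lem}\label{lem:kernel}
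There are a perfect complex $\K$ on $X\times X$ and a morphism $u\colon\mathcal I\to\K$ that is an isomorphism over $U:=X\times X^\circ$.
\end{lem}
\begin{proof}
The sheaf $\cO_\Delta|_U$ is perfect, since its support lies in the smooth open set $X^\circ\times X^\circ$. By Proposition~\ref{prop:facts}(4) there is a perfect complex $\K_0$ with $\K_0|_U\cong\mathcal I|_U$. By Proposition~\ref{prop:facts}(3) this isomorphism is represented by morphisms
$$\mathcal I\to\mathcal R\leftarrow\K_0$$
in $\D^b(X\times X)$, both invertible over $U$. Let $S$ be the cone of $\K_0\to\mathcal R$. It is supported on the complement of $U$.

Choose sections $f_1,\dots,f_s$ of an ample line bundle $\mathcal L$ whose common zero set is this complement. Choose $a$ so large that each $f_i^a\colon S\to S\otimes\mathcal L^a$ is zero in the derived category. Let $J_i:=\Sigma^{-1}\cone(f_i^a\colon\cO\to\mathcal L^a)$, with its canonical morphism $J_i\to\cO$, and let
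$$J:=\cone(J_1\otimes\dots\otimes J_s\to\cO).$$
Then $J$ is perfect, and $\cO\to J$ is invertible over $U$.

Each $J_i\otimes S\to S$ is a split epimorphism, hence so is $J_1\otimes\dots\otimes J_s\otimes S\to S$. Therefore $S\to J\otimes S$ is zero. It follows that $\mathcal R\to J\otimes\mathcal R$ lifts to a morphism $\mathcal R\to J\otimes\K_0$, which is invertible over $U$. Put $\K:=J\otimes\K_0$, and let $u$ be the composition $\mathcal I\to\mathcal R\to\K$.
\end{proof}

\subsection{The proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:facts}(5) we may regard $\T$ as a thick subcategory of some $\D(A)$. Represent the morphism $u$ of Lemma~\ref{lem:kernel} by a chain map between semi-free bimodules. Tensoring with these bimodules gives a morphism of functors $u\colon I\to K$ in the sense of Section~3. The functors $I$, $K$ and $F=\Sigma^{-1}\cone(u)$ induce the Fourier--Mukai functors, from the first factor to the second, with kernels $\mathcal I$, $\K$ and $\Sigma^{-1}\cone(u)$.

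Fix $n\geq2$ and let $\G$ be the class of Proposition~\ref{prop:generates}. It satisfies (M1). We check the other two conditions. Let $M\in\T$.

We have $I(M)\cong M\oplus\Sigma M$. By Proposition~\ref{prop:facts}(2), the kernel $\K$ lies in the thick subcategory generated by the line bundles $\cO(i)\boxtimes\cO(i)$. Such a line bundle sends $M$ to $\mathrm R\Gamma(X,M(i))\otimes_k\cO_X(i)$. Hence $K(M)$ is perfect, and $F(M)\in\T$. The kernel of $F$ vanishes on $X\times X^\circ$, so $F(M)$ is supported on $X\setminus X^\circ$. Thus $F(M)\in\N\subseteq\G$, which proves (M2).

Since $\Phi(F(M))=0$, there is a $t$-linear isomorphism $\Phi(K(M))\cong\Phi(M)\oplus\Phi(\Sigma M)$. So $K$ preserves $\G$. As $K(M)$ is perfect and $X$ is projective, $\Hom^*(K(M),K(M))$ is finite dimensional. This proves (M3).

So $\G$ is a measuring class with $\gen\G_{n-1}\neq\T$. By Proposition~\ref{prop:facts}(1) and Theorem~\ref{thm:interval}, $\OSpec X$ contains every $\ell\geq\Rdim X$ with $2(\ell+1)^2\leq n-1$. Since $n$ was arbitrary, the theorem follows.
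\end{proof}

\begin{cor}\label{cor:normal}
Let $X$ be a normal projective variety over an algebraically closed field $k$.
\begin{enumerate}
\item If $X$ is not a point or a curve of genus at most one, then
$$\OSpec X=\{\ell\in\mathbb Z\mid\ell\geq\Rdim X\}.$$
\item If $k$ has characteristic zero, then $\OSpec X$ is an interval in all cases.
\end{enumerate}
\end{cor}
\begin{proof}
(1) If $X$ is a curve, take $C=X$. Otherwise let $d:=\dim X\geq2$, and let $H$ be a hyperplane section. The singular locus has codimension at least two. By Bertini's theorem, $d-1$ general members of $|aH|$ meet in a smooth curve contained in $X^\circ$. By adjunction its canonical bundle has degree
$$a^{d-1}\bigl(K_X\cdot H^{d-1}+(d-1)a\,H^d\bigr),$$
which is positive for large $a$. So some connected component has genus at least two, and Theorem~\ref{thm:main} applies.

(2) The remaining spectra are $\{0\}$ for a point, $\{1,2\}$ for $\PP^1$ by \cite[Proposition~15]{Or}, and $\{1,2,3,4\}$ for an elliptic curve by \cite{BFK}.
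\end{proof}

\subsection{Two examples}
\begin{exm}
We spell out Lemma~\ref{lem:matrices} for $n=3$. The vertices are $\emptyset,1,11,12$, and
$$V=k[t]/(t^3)\oplus k[t]/(t^2)\oplus k\oplus k.$$
The map $q\colon V^2\to V$ kills the four one dimensional summands of $V^2$. On the other four it is given by
$$V_{\emptyset,2}\xrightarrow{\ \cong\ }V_\emptyset,\qquad V_{\emptyset,1}\twoheadrightarrow V_1,\qquad V_{1,1}\twoheadrightarrow V_{11},\qquad V_{1,2}\twoheadrightarrow V_{12}.$$
Its kernel is seven dimensional and killed by $t$. In contrast, the kernel of $\operatorname{pr}_2$ is $V$, on which $t^2\neq0$.
\end{exm}

\begin{exm}
Let $X$ be a K3 surface, an abelian variety of dimension at least two, or a smooth cubic fourfold. Then $\OSpec X=\{r,r+1,r+2,\dots\}$ with $r=\Rdim X$. For the cubic fourfold this holds whether or not $X$ is rational. The same description applies to a projective cone over a smooth plane cubic, where $\D^b(X)$ is not $\Ext$-finite.
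\end{exm}

\section{Some open questions}

\subsection{More general schemes}
Orlov's question is posed for all quasi-projective schemes. We use projectivity to verify (M3), which ensures that the object $Z'$ of Proposition~\ref{prop:step} is built from finitely many cells. We do not know whether a smooth variety that is not projective can have a gap. Our argument also says nothing about non-normal projective varieties whose smooth locus contains no curve as in Theorem~\ref{thm:main}, or about elliptic curves in positive characteristic.

\subsection{Admissible subcategories}
A second conjecture in \cite{BFK} states that a gap of an admissible subcategory of $\D^b(X)$ forces a gap of at least the same length in $\D^b(X)$. For smooth projective $X$, Corollary~\ref{cor:normal} turns this into the statement that no admissible subcategory has a gap. By Corollary~\ref{cor:proper}, a counterexample must have finite spectrum. The categories with spectrum \eqref{eq:An} are $\mathbb Z/2$-graded. Is there a smooth and proper $\mathbb Z$-graded dg algebra whose spectrum has a gap?

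\subsection{The lower end of the interval}
Theorem~\ref{thm:main} shows that for the varieties it covers the spectrum carries no information beyond its minimum. The proof does not determine this minimum. Orlov conjectures that it is $\dim X$ for smooth $X$ \cite[Conjecture~10]{Or}. For the smooth varieties in Corollary~\ref{cor:normal}(1), his conjecture is now equivalent to the equality $\OSpec X=\{\dim X,\dim X+1,\dots\}$.

\end{document}
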